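\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Odd}{\operatorname{Odd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Bd}{\mathrm{Bd}}
\newcommand{\Pow}{\mathrm{Pow}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Val}{\mathrm{Val}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{NotationAssumption}[theorem]{Notation and Assumptions}
\numberwithin{equation}{section}

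\begin{document}

\title{Ax's problem for rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ax gave an algorithm which decides whether a system of polynomial equations over $\Z$ is solvable modulo all but finitely many primes, and showed that the primes modulo which it is solvable are described by Frobenius classes. The analogue of this problem for rational curves asks instead for a solution in rational functions over $\Fb_p$, not all constant.

We prove that the sets of primes modulo which a scheme of finite type over $\Z$ contains a rational curve are exactly the recursively enumerable sets of primes. Away from $2$, $3$ and $5$, the scheme can be taken smooth and affine, with geometrically integral fibres and with no rational curve in characteristic zero. It follows that Ax's problem for rational curves has a negative answer. We obtain the same conclusions for the solvability in $\F_p(t)$ of systems over $\Z[t]$, improving a result of Pasten, Pheidas and Vidaux which requires a predicate for a valuation ring.
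\end{abstract}

\maketitle

AMS Subject Classification: 03B25, 11U05, 14G17

\section{Introduction}

In two papers of 1967 and 1968, J. Ax \cite{Ax1,Ax2} gave a positive answer to the following question:\\

\noindent\emph{Is there an algorithm which decides whether a system of polynomial equations over $\Z$ has a solution in $\F_p$ for all but finitely many primes $p$?}\\

His method also describes the set of primes for which there is a solution. Up to a finite set, it is defined by a condition on the Frobenius class of $p$ in a finite Galois extension of $\Q$. In particular, it is either finite or of positive rational density.

One can ask the same question with points replaced by rational curves. We denote this problem by $\mathbf{Ax}(\mathrm{RC})$:\\

\noindent\emph{Is there an algorithm which decides whether a system of polynomial equations over $\Z$ has a non-constant solution in $\Fb_p(t)$ for all but finitely many primes $p$?}\\

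A rational curve in characteristic zero gives one modulo almost every prime, but reduction can also create rational curves. For instance, Shioda and Katsura \cite{SK} proved that the Fermat surface of degree $m\geq4$ is unirational modulo a prime $p\nmid m$ exactly when some power of $p$ is congruent to $-1$ modulo $m$. This is again a condition on a Frobenius class, and it leads to a second question:\\

\noindent\emph{Which sets of primes occur as the set of all $p$ modulo which a given variety contains a rational curve?}\\

If we allow $t$ in the coefficients and keep the prime field as field of constants, we obtain the problem $\mathbf{Ax}(\F_p(t))$:\\

\noindent\emph{Is there an algorithm which decides whether a system of polynomial equations over $\Z[t]$ has a solution in $\F_p(t)$ for all but finitely many primes $p$?}\\

For a fixed prime $p$, Hilbert's Tenth Problem over $\F_p(t)$ was solved in the negative by Pheidas \cite{Ph91} in 1991 for odd $p$, and by Videla \cite{Vi} in 1994 for $p=2$. In 2017, Eisentr\"ager and Shlapentokh \cite{ES} treated all function fields of characteristic $p$ which do not contain $\Fb_p$. The equations in these proofs have degrees which grow with $p$, so they give no information on the questions above. The language in which $t$ is replaced by a predicate for non-constant elements was studied by Pheidas and Zahidi in \cite{PZ}.

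The closest earlier work is that of Pasten, Pheidas and Vidaux \cite{PPV}, from 2014. They interpreted arithmetic in the polynomial rings $\F_p[t]$ by positive existential formulas which do not depend on $p$, and deduced that Ax's problem for these rings has a negative answer. For the fields $\F_p(t)$ they reached this conclusion after adding to the language a predicate for the valuation ring at $t=0$. A main step in their proof is a uniform definition of the relation ``$y=x^{p^n}$ for some $n\in\Z$''. It comes from the description of B\"uchi sequences in positive characteristic, due to Pheidas and Vidaux \cite{PV} for rational functions and to Shlapentokh and Vidaux \cite{SV} for function fields (see also Pasten \cite{Pa}).

In this paper we answer the three questions. Every recursively enumerable set of primes occurs (see Theorems \ref{main} and \ref{main2} below), and hence both $\mathbf{Ax}(\mathrm{RC})$ and $\mathbf{Ax}(\F_p(t))$ have a negative answer.

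In the case of rational curves no valuation is available, and the usual way of defining one fails because every conic over $\Fb_p(t)$ has a point. We bound degrees instead. The twist of a supersingular elliptic curve by $t^q-t$ has the largest possible rank, as in the examples of Tate and Shafarevich \cite{TS}, and its points realize every square class supported on $\PP^1(\F_q)$. We can therefore express that the zeros of odd order of $x,x+1,\dots,x+4$ lie in $\PP^1(\F_q)$, and a count of the zeros of $dx$ then bounds the separable degree of $x$.

The use of elliptic curves together with parity conditions on valuations goes back to Pheidas \cite{Ph00}. A height bound in terms of contacts of odd order with five points is central to the recent work on Hilbert's Tenth Problem over $\Q$ of OpenAI \cite{OAI} and of Bhargava and Burungale \cite{BB}. The congruence from which we obtain multiplication is the one used by Pheidas in \cite{Ph87}.

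The statements use the following notation.

\begin{notation}
\begin{enumerate}
\item Let $V$ be a scheme of finite type over $\Z$ and let $k$ be an algebraically closed field. We say that $V$ \emph{contains a rational curve over $k$} if $V(k(t))\neq V(k)$.
\item Let $\mathcal R(V)$ be the set of primes $p$ such that $V$ contains a rational curve over $\Fb_p$.
\item A recursively enumerable set is always given by a program which lists it.
\end{enumerate}
\end{notation}

\begin{theorem}\label{main}
Given a recursively enumerable set $S$ of primes, one can compute a smooth affine scheme $W$ over $\Z[1/30]$, with geometrically integral fibres, such that for every algebraically closed field $k$ the following holds.
\begin{enumerate}
\item If $k$ has characteristic $p\geq7$, then $W$ contains a rational curve over $k$ if and only if $p\in S$.
\item If $k$ has characteristic $0$, then $W$ contains no rational curve over $k$.
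\end{enumerate}
\end{theorem}

\begin{theorem}\label{main2}
Given a recursively enumerable set $S$ of primes, one can compute a system of polynomial equations over $\Z[t]$ which, for every prime $p\geq7$, has a solution in $\F_p(t)$ if and only if $p\in S$.
\end{theorem}

These theorems have the following consequences.

\begin{corollary}\label{cor}
A set of primes is equal to $\mathcal R(V)$ for some scheme $V$ of finite type over $\Z$ if and only if it is recursively enumerable. There is a smooth affine $V$ for which the least degree of a rational curve modulo $p$, for $p\in\mathcal R(V)$, is not bounded by any recursive function of $p$.
\end{corollary}

\begin{corollary}\label{cor2}
The problems $\mathbf{Ax}(\mathrm{RC})$ and $\mathbf{Ax}(\F_p(t))$ have a negative answer. In both cases, the set of systems which have a solution of the required kind for all but finitely many $p$ is $\Sigma^0_3$-complete, and the set of those which have one for infinitely many $p$ is $\Pi^0_2$-complete.
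\end{corollary}

Our construction uses inequations in an essential way, and we do not know whether $W$ can be taken projective in Theorem \ref{main}.

\section{Technical preliminaries}

\begin{NotationAssumption}\label{not}
The following conventions hold in Sections 2 to 4.
\begin{enumerate}
\item The field $k$ is algebraically closed, of characteristic $p\geq7$ or $0$, and $K=k(t)$. In characteristic $0$, every power of $p$ is to be read as $1$. We write $\N=\{0,1,2,\dots\}$.
\item For $x\in K^*$, let $\dv(x)$ be its divisor, and let $\Odd(x)$ be the set of points $P\in\PP^1(k)$ such that $\ord_Px$ is odd. This set has even cardinality, and it is empty if and only if $x$ is a square.
\item A non-constant $x\in K$ can be written uniquely as $x=\tilde x^{\,p^{\nu(x)}}$ with $\tilde x\in K$ and $d\tilde x\neq0$. Put $\delta(x)=\deg\tilde x$. For $x\in k$, put $\tilde x=x$ and $\delta(x)=0$.
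\item Write $p^{\Z}=\{p^n:n\in\Z\}$. For $q\in p^\Z$, the power $x^q$ is taken in the perfect closure of $K$.
\item A \emph{formula} is a finite system of polynomial equations over $\Z$ in which some of the variables, the \emph{witnesses}, are existentially quantified. The condition $a\neq0$ stands for $\exists b\,(ab=1)$. None of our formulas depends on $p$.
\end{enumerate}
\end{NotationAssumption}

\begin{lemma}\label{count}
Let $x\in K$ be non-constant and let $b_1,\dots,b_m\in k$ be distinct. There are at least
$$
(m-4)\delta(x)+4
$$
points at which some $x+b_i$ has a zero of order exactly $p^{\nu(x)}$. In particular, at most three of the $x+b_i$ are squares.
\end{lemma}

\begin{proof}
Taking $p^{\nu(x)}$-th roots, we may assume that $x=\tilde x$. Let $d=\deg x$. The non-zero differential $dx$ has at most $2d$ poles, hence at most $2d-2$ zeros, counted with multiplicity. A zero of order $e\geq2$ of $x+b_i$ is a zero of $dx$ of order at least $e-1\geq e/2$. So the multiple zeros account for at most $4d-4$ of the $md$ zeros of the functions $x+b_i$, and the others are simple. The last assertion follows because $p^{\nu(x)}$ is odd.
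\end{proof}

Let $\Fr(x,y)$ be the formula
$$
\exists w_0,\dots,w_6\ \bigwedge_{i=0}^{6}\ (x+i)(y+i)=w_i^2.
$$
With a larger number of squares, the next lemma is contained in the results of \cite{PV,SV} (see also \cite{PPV,Pa}). We give a direct proof.

\begin{lemma}\label{frob}
For $x,y\in K$, the formula $\Fr(x,y)$ holds if and only if either $x$ and $y$ are both constant, or both are non-constant and $y=x^q$ for some $q\in p^\Z$.
\end{lemma}

\begin{proof}
The formula holds for constants. If $y=x^q$, we may assume by symmetry that $q\geq1$, and take $w_i=(x+i)^{(q+1)/2}$.

Conversely, suppose that $\Fr(x,y)$ holds. If exactly one of the two functions were constant, six translates of the other would be squares, contrary to Lemma \ref{count}. So suppose that both are non-constant. Since $x+i=(\tilde x+i)^{p^{\nu(x)}}$, and similarly for $y$, the formula $\Fr(\tilde x,\tilde y)$ holds. We may assume that $d=\deg\tilde x\geq\deg\tilde y$. By Lemma \ref{count}, there are at least $3d+4$ points which are simple zeros of some $\tilde x+i$. At such a point $\tilde y+i$ has odd order, so the point is a pole of $\tilde y$ or a zero of $\tilde x-\tilde y$. As $\tilde y$ has at most $d$ poles, the function $\tilde x-\tilde y$ has more than $2d$ zeros. Hence $\tilde x=\tilde y$.
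\end{proof}

In particular, $\Fr(x,0)$ says that $x$ is constant. We also need to raise different functions to the same power of $p$. Let $\Syn(s,u;x,y)$ be the formula
$$
xy\neq0\ \wedge\ \Fr(x,y)\ \wedge\ \Fr(sx,uy)\ \wedge\ \Fr((s+1)x,(u+1)y).
$$

\begin{lemma}\label{syn}
Let $s,u\in K$ be non-constant, with $u=s^q$ and $q\in p^\Z$, and let $x,y\in K^*$.
\begin{enumerate}
\item If $y=x^q$, then $\Syn(s,u;x,y)$ holds.
\item If $\Syn(s,u;x,y)$ holds, then either $y=x^q$, or $x$ and $y$ are both constant. In both cases $\dv(y)=q\dv(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from Lemma \ref{frob}, since $u+1=(s+1)^q$. For Item (2), by the same lemma we may assume that $x$ is non-constant and that $y=x^{q_1}$ with $q_1\in p^\Z$. Suppose that $q_1\neq q$, and let $\sigma$ be $s$ or $s+1$. If $\sigma x$ is constant, then $\dv(x)=-\dv(\sigma)$. Otherwise $\sigma^qy=(\sigma x)^{q_2}$ for some $q_2\in p^\Z$, so that
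$$
(q-q_2)\dv(\sigma)=(q_2-q_1)\dv(x).
$$
Here $q_2\neq q_1$, since otherwise we would get $q=q_2=q_1$. Thus the non-zero divisor $\dv(x)$ is a rational multiple of both $\dv(s)$ and $\dv(s+1)$. This is impossible, because $s+1$ is a unit at the zeros of $s$.
\end{proof}

Let $\Supp(D,z)$ be the formula which says that there are $\lambda,X,Y,w$ such that
\begin{equation}\label{supp}
\begin{gathered}
\Fr(\lambda,0),\qquad DY\lambda(\lambda-1)\neq0,\\
DY^2=X(X-1)(X-\lambda),\qquad z=Xw^2.
\end{gathered}
\end{equation}

\begin{lemma}\label{sound}
If \eqref{supp} holds in $K$, then $X\neq0$ and $\Odd(X)\subseteq\Odd(D)$. Hence either $z=0$ or $\Odd(z)\subseteq\Odd(D)$.
\end{lemma}

\begin{proof}
We have $\lambda\in k\setminus\{0,1\}$, and $X\neq0$ because $DY\neq0$. If $P$ is a zero or a pole of $X$, then $\ord_PD+2\ord_PY$ equals $\ord_PX$ or $3\ord_PX$ respectively. So $\ord_PX$ and $\ord_PD$ have the same parity.
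\end{proof}

For $D=t^q-t$ the converse is true.

\begin{lemma}\label{complete}
Let $k=\Fb_p$, let $q>1$ be a power of $p$, and let $z\in K$. If $z=0$ or $\Odd(z)\subseteq\PP^1(\F_q)$, then $\Supp(t^q-t,z)$ holds.
\end{lemma}

\begin{proof}
The case $z=0$ follows from the case $z=1$ on replacing $w$ by $0$. So let $z\neq0$, and write $\Omega=\Odd(z)$ and $D=t^q-t$. Let $C$ be the smooth projective curve with equation $\eta^2=D$, let $g=(q-1)/2$ be its genus, $\iota$ its hyperelliptic involution and $J$ its Jacobian. Choose $\lambda\in k$ such that the elliptic curve
$$
E:\ y^2=x(x-1)(x-\lambda)
$$
is supersingular.

The map $c\mapsto c^q-c$ on $\F_{q^2}$ is $\F_q$-linear with kernel $\F_q$, so its image is a line. Since every element of $\F_q$ is a square in $\F_{q^2}$, the non-zero elements of this line are all squares or all non-squares. Therefore
$$
\#C(\F_{q^2})=1+q+(1\pm1)(q^2-q)=q^2+1\pm2gq.
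$$
By the Weil bound, the eigenvalues of Frobenius over $\F_{q^2}$ are all equal to $\mp q$. By Tate's theorem \cite{Ta}, $J$ is isogenous over $k$ to $E^g$, and so $\Hom(J,E)$ is free of rank $4g$. A homomorphism which kills $J[2]$ is divisible by $2$, so the restriction map
\begin{equation}\label{res}
\Hom(J,E)/2\Hom(J,E)\longrightarrow\Hom(J[2],E[2])
\end{equation}
is injective. Both sides have dimension $4g$ over $\F_2$, hence it is bijective.

For $c\in\PP^1(\F_q)$, let $P_c$ be the point of $C$ above $c$. The group $J[2]$ is generated over $\F_2$ by the classes $[P_c-P_\infty]$ with $c\in\F_q$, and the only relation is that their sum is zero. Let $e_c\in E[2]$ be the origin if $c\in\Omega$, and the point $(1,0)$ otherwise. Since $\PP^1(\F_q)\setminus\Omega$ has even cardinality, the sum of all the $e_c$ is zero. As $q$ is odd, the rule
$$
[P_c-P_\infty]\longmapsto e_c-e_\infty
$$
therefore defines a homomorphism $J[2]\to E[2]$. By \eqref{res}, it is the restriction of some $\psi\in\Hom(J,E)$. Adding an element of $2\Hom(J,E)$ if necessary, we may assume that $\psi\neq0$.

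The morphism $\varphi\colon C\to E$ given by $\varphi(P)=\psi([P-P_\infty])+e_\infty$ is non-constant, and it satisfies $\varphi\circ\iota=-\varphi$ and $\varphi(P_c)=e_c$. Hence $x\circ\varphi=X$ and $y\circ\varphi=\eta Y$ for some $X,Y\in K^*$, and
$$
DY^2=X(X-1)(X-\lambda).
$$
By Lemma \ref{sound}, $\Odd(X)\subseteq\PP^1(\F_q)$. If $c\in\PP^1(\F_q)\setminus\Omega$, then $X(c)=1$. If $c\in\Omega$, then $X$ has a pole at $c$, and $3\ord_cX=\ord_cD+2\ord_cY$ is odd. Thus $\Odd(X)=\Omega$, and $z/X$ is a square.
\end{proof}

Let $\Bd(D,x)$ be the conjunction of the formulas $\Supp(D,x+i)$ for $i=0,\dots,4$.

\begin{corollary}\label{bound}
\begin{enumerate}
\item If $\Bd(D,x)$ holds, then $\delta(x)\leq\#\Odd(D)$.
\item If $\Bd(D,x)$ holds and $D$ is constant, then $x$ and all the witnesses are constant.
\item Given finitely many $x\in\Fb_p(t)$, there are arbitrarily large powers $q$ of $p$ such that $\Bd(t^q-t,x)$ holds in $\Fb_p(t)$ for all of them.
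\end{enumerate}
\end{corollary}

\begin{proof}
Item (1) follows from Lemma \ref{sound} and Lemma \ref{count} with $m=5$. In Item (2), $x$ is constant by Item (1). In each instance of \eqref{supp}, $\lambda$ is constant and $(X,Y)$ is a $K$-point of a curve of genus one over $k$, so it is constant. The remaining witnesses are square roots and inverses of constants. For Item (3), take $q$ such that $\PP^1(\F_q)$ contains the zeros and poles of all the non-zero functions $x+i$, and apply Lemma \ref{complete}.
\end{proof}

\section{Intermediate Theorem}

In this section we translate arithmetic conditions into formulas whose only parameter is an arbitrary non-constant function. We assume that $k$ has characteristic $p\geq7$.

\begin{notation}
An \emph{elementary system} $\Sigma$ in the unknowns $a_1,\dots,a_n$ is a finite set of conditions of the forms
$$
a_j=1,\qquad a_i+a_j=a_l,\qquad a_ia_j=a_l,\qquad \Pow(a_j).
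$$
A \emph{$p$-solution} of $\Sigma$ is a tuple of rational numbers which satisfies these conditions when $\Pow(a)$ is read as $a\in p^\Z$.
\end{notation}

\begin{theorem}\label{inter}
Given an elementary system $\Sigma$, one can compute a formula $\Theta(s)$ with the following properties, for every $p\geq7$.
\begin{enumerate}
\item If $\Sigma$ has a $p$-solution in $\N$, then $\Theta(t)$ holds in $\Fb_p(t)$.
\item If $\Theta(s)$ holds in $K$ for some non-constant $s$, then $\Sigma$ has a $p$-solution in $\Z[1/p]$.
\end{enumerate}
\end{theorem}

We first write down the formula. Fix an integer $L$ such that
\begin{equation}\label{L}
7^{L-3}>2(80n)^3+1.
\end{equation}
The formula $\Theta(s)$ begins by asking for $u_1,\dots,u_L$ such that
\begin{equation}\label{tower}
\Fr(s,u_1),\qquad u_1\neq s,\qquad \Syn(s,u_1;u_m,u_{m+1})\quad(1\leq m<L).
\end{equation}
For non-constant $s$, Lemmas \ref{frob} and \ref{syn} show that this means $u_m=s^{q_0^m}$ for some $q_0\in p^\Z$ with $q_0\neq1$. We write
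$$
q=q_0^L\qquad\text{and}\qquad D=u_1-s.
$$
Next, for each $c\in\{0,\dots,4\}$ separately, and with $\sigma=s+c$, the formula asks for non-zero $x_1,\dots,x_n$ subject to the conditions below. The intended value of $x_j$ is $\sigma^{a_j}$.
\begin{enumerate}
\item[(A)] For every $j$, $\Bd(D,x_j)$ and $\Bd(D,\sigma x_j)$.
\item[(B)] For each condition $a_j=1$, $a_i+a_j=a_l$ or $\Pow(a_j)$ of $\Sigma$, respectively $x_j=\sigma$, $x_ix_j=x_l$ or $\Fr(\sigma,x_j)$.
\item[(C)] For each condition $a_ia_j=a_l$ of $\Sigma$, there is $U$ with $\Fr(\sigma,U)$, say $U=\sigma^Q$ with $Q\in p^\Z$, and there are non-zero $z_1,z_2$ such that
\begin{equation}\label{mult}
\sigma^{Q-1}=x_j^{q-1}z_1^{(q-1)^2}\qquad\text{and}\qquad x_i^{Q-1}=x_l^{q-1}z_2^{(q-1)^2}.
\end{equation}
\end{enumerate}
To turn \eqref{mult} into a formula, we expand the exponents and clear denominators. Then we replace each $q$-th power $y^q$ by a witness $y_1$ subject to $\Syn(\sigma,u_L+c;y,y_1)$, doing this twice for a $q^2$-th power, and each $Q$-th power $y^Q$ by a witness $y_2$ subject to $\Syn(\sigma,U;y,y_2)$. By Lemma \ref{syn}, the resulting formula holds if $q,Q\geq1$ and \eqref{mult} holds. Conversely, it implies that the two sides of each equation in \eqref{mult} have the same divisor.

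\begin{lemma}\label{small}
Let $a\in\Z[1/p]$ and $B\geq1$. If each of $a$ and $a+1$ is the product of an element of $p^\Z$ and an integer of absolute value at most $B$, then the numerator and the denominator of $a$ have absolute value at most $2B$.
\end{lemma}

\begin{proof}
If $a\in\Z$, then one of $a$ and $a+1$ is prime to $p$, so $|a|\leq B+1$. Otherwise $a=m/p^e$ with $e\geq1$ and $p\nmid m$. Then $|m|\leq B$ and $|m+p^e|\leq B$, so $p^e\leq2B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inter}]
(1) Let $(a_1,\dots,a_n)$ be a $p$-solution in $\N$. Take $s=t$ and, for each $c$, $x_j=\sigma^{a_j}$. Then (B) holds. By Corollary \ref{bound} (3), we can choose $q_0>1$ such that (A) holds. For a condition $a_ia_j=a_l$, take $Q=q^{a_j}$. By the binomial theorem,
$$
e=\frac{Q-1-a_j(q-1)}{(q-1)^2}
$$
is an integer, and \eqref{mult} holds with $z_1=\sigma^e$ and $z_2=\sigma^{a_ie}$.

(2) Put $\rho=\max(q_0,q_0^{-1})$, so that $\rho\geq7$. Both $s$ and $u_1$ are obtained from $\tilde s$ by iterating Frobenius, so
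$$
D=\pm(\tilde s^{\,\rho}-\tilde s)^{p^\mu}
$$
for some $\mu\geq0$. Hence $\tilde s$ maps $\Odd(D)$ into $\PP^1(\F_\rho)$, and
$$
\#\Odd(D)\leq(\rho+1)\delta(s)\leq2\rho\,\delta(s).
$$

We have no control on $\delta(s)$, and we remove it by averaging. Let $\mathcal X$ be the list of the $10n$ functions $x_j$ and $\sigma x_j$, for the five values of $c$. By (A) and Corollary \ref{bound} (1),
$$
\sum_{P\in\PP^1(k)}\ \sum_{x\in\mathcal X}|\ord_P\tilde x|=\sum_{x\in\mathcal X}2\delta(x)\leq40n\rho\,\delta(s).
$$
By Lemma \ref{count}, there are more than $\delta(s)$ points at which one of $s,s+1,\dots,s+4$ has a zero of order $p^{\nu(s)}$. So one of these points, say $P$, satisfies
\begin{equation}\label{avg}
|\ord_P\tilde x|\leq B:=40n\rho\qquad\text{for all }x\in\mathcal X.
\end{equation}
Fix the value of $c$ for which $\sigma=s+c$ vanishes at $P$, and consider from now on the witnesses attached to this value. Define a homomorphism
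$$
v\colon K^*\to\Z[1/p],\qquad v(x)=p^{-\nu(s)}\ord_Px,
$$
so that $v(\sigma)=1$, and put $a_j=v(x_j)$. By (B) and Lemma \ref{frob}, the $a_j$ satisfy all the conditions of $\Sigma$ except perhaps those of the form $a_ia_j=a_l$.

Consider such a condition. Applying $v$ to \eqref{mult} gives
$$
\begin{aligned}
Q-1&=(q-1)a_j+(q-1)^2v(z_1),\\
(Q-1)a_i&=(q-1)a_l+(q-1)^2v(z_2).
\end{aligned}
$$
Eliminating $Q$, and recalling that $q=\rho^{\pm L}$, we get
$$
a_ia_j-a_l\in(q-1)\Z[1/p]=(\rho^L-1)\Z[1/p].
$$
Since $\rho^L-1$ is prime to $p$, it divides the numerator of $a_ia_j-a_l$. On the other hand, $a_j+1=v(\sigma x_j)$ for every $j$, so by \eqref{avg} Lemma \ref{small} applies to $a_1,\dots,a_n$. The numerator of $a_ia_j-a_l$ therefore has absolute value at most
$$
2(2B)^3=2(80n)^3\rho^3<\rho^L-1,
$$
where the last inequality follows from \eqref{L}. Hence $a_ia_j=a_l$.
\end{proof}

\section{Proof of Theorem \ref{main}}

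We first close the gap between $\N$ and $\Z[1/p]$ in Theorem \ref{inter}. Following Poonen \cite{Po}, we use traces of quaternions of norm one. The quaternion algebra is chosen existentially, so that the conditions do not depend on $p$. The standard facts on quaternion algebras which we use can be found in \cite{Vo}.

Write $\square_4$ for a sum of four squares of new unknowns. Let $\Int(x)$ say that there are $q,Q,d,n,r,m$ and $\alpha_l,\beta_l,\gamma_l,\varepsilon_l$, for $l=1,2,3$, such that
$$
\begin{gathered}
\Pow(q),\qquad\Pow(Q),\qquad Q=1+\square_4,\qquad n=1+\square_4,\\
d=7+8\,\square_4,\qquad r^2+q=dm,\\
\alpha_l^2+d\beta_l^2+q\gamma_l^2+dq\varepsilon_l^2=n^2\quad(l=1,2,3),\\
nx=(Q+1)(\alpha_1+\alpha_2+\alpha_3).
\end{gathered}
$$
We will use the set
\begin{equation}\label{U}
\mathcal U=\{\xi\in\F_p:\xi^2-1\text{ is not a square}\}.
\end{equation}
It has $(p-1)/2$ elements, since the Legendre symbols of the $\xi^2-1$ add up to $-1$.

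\begin{lemma}\label{int}
Let $p\geq7$ and $x\in\Z[1/p]$. If $\Int(x)$ holds with witnesses in $\Z[1/p]$, then $x\in\Z$. If $x\in\Z$, then $\Int(x)$ holds with witnesses in $\Z$.
\end{lemma}

\begin{proof}
Suppose that $q,d,r,m\in\Z[1/p]$ satisfy their conditions, and let $H$ be the quaternion algebra $(-d,-q)$ over $\Q$. It is ramified at infinity because $d,q>0$. It splits at $2$ because $-d\in1+8\Z_2$. It splits at every odd prime $\ell\neq p$: either $d$ and $q$ are both $\ell$-adic units, or $\ell$ divides $d$ and $-q$ is a non-zero square modulo $\ell$. By Hilbert reciprocity, $H$ is ramified exactly at $p$ and at infinity.

If $\Int(x)$ holds, then $2\alpha_l/n$ is the reduced trace of an element of reduced norm $1$ in the division algebra $H\otimes\Q_p$. Such a trace lies in $\Z_p$. Also $Q\in\Z$, because $Q\geq1$. Hence $x\in\Z_p\cap\Z[1/p]=\Z$.

Conversely, let $x\in\Z$ and take $q=p$. By quadratic reciprocity and Dirichlet's theorem, there is a prime $d\equiv7\pmod8$ modulo which $-p$ is a square. This provides $r$ and $m$. Take a power $Q\geq p$ of $p$ with $Q>2|x|$. By the Cauchy--Davenport theorem $\mathcal U+\mathcal U+\mathcal U=\F_p$, since $3(p-1)/2-2\geq p$. Hence we can write
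$$
\frac{x}{Q+1}=\xi_1+\xi_2+\xi_3,
$$
where the $\xi_l$ are $p$-integral rational numbers which reduce into $\mathcal U$. Choosing $\xi_1$ and $\xi_2$ of absolute value less than $1/4$, we have $|\xi_l|<1$ for all $l$. The field $\Q(\sqrt{\xi_l^2-1})$ splits neither at $p$ nor at infinity, so it embeds in $H$. The image of $\xi_l+\sqrt{\xi_l^2-1}$ has reduced norm $1$ and reduced trace $2\xi_l$. Let $n\geq1$ be a common denominator for the coordinates of these three quaternions, and let $\alpha_l,\beta_l,\gamma_l,\varepsilon_l$ be the numerators. Lagrange's four squares theorem provides the remaining witnesses.
\end{proof}

\begin{lemma}\label{system}
Given a recursively enumerable set $S$ of primes, one can compute an elementary system $\Sigma$ such that, for $p\geq7$, the following are equivalent: $p\in S$; $\Sigma$ has a $p$-solution in $\N$; $\Sigma$ has a $p$-solution in $\Z[1/p]$.
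\end{lemma}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}, one can compute a polynomial $G$ over $\Z$ such that an integer $a$ lies in $S$ if and only if $G(a,b_1,\dots,b_m)=0$ for some integers $b_i$. Consider the conditions
$$
\Pow(a),\qquad\Int(a),\qquad\Int(b_1),\ \dots,\ \Int(b_m),\qquad G(a,b_1,\dots,b_m)=0.
$$
By Lemma \ref{int}, if $p\in S$ they can be satisfied in $\Z$, with $a=p$. If they are satisfied in $\Z[1/p]$, then $a$ is both a power of $p$ and an element of $S$, so $a=p\in S$. To obtain $\Sigma$, replace each unknown not subject to $\Pow$ by a difference of two unknowns. Then rearrange each equation so that both sides are non-zero polynomials with coefficients in $\N$, and introduce an unknown for each subterm.
\end{proof}

Next we exclude the rational curves along which $s$ is constant.

\begin{lemma}\label{affine}
Given a recursively enumerable set $S$ of primes, one can compute an affine scheme $V$ of finite type over $\Z$ which satisfies Items (1) and (2) of Theorem \ref{main}.
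\end{lemma}

\begin{proof}
Let $\Theta(s)$ be the formula which Theorem \ref{inter} attaches to the system of Lemma \ref{system}, and let $y_1,\dots,y_N$ be its witnesses. Define $V$ by the equations of $\Theta(s)$ together with
$$
\Fr(s,u),\qquad u\neq s,\qquad\Bd(u-s,y_j)\quad(j=1,\dots,N),
$$
taking as coordinates $s$, $u$ and all the witnesses.

If $p\geq7$ lies in $S$, then $\Theta(t)$ holds in $\Fb_p(t)$. By Corollary \ref{bound} (3), the remaining conditions hold with $u=t^q$ for a suitable $q$. So $V$ contains a rational curve over $\Fb_p$, and hence over $k$.

Conversely, take a point of $V(K)$. If $s$ is constant, then so is $u$, by Lemma \ref{frob}, and so are the witnesses of the first two conditions. By Corollary \ref{bound} (2), all the other coordinates are constant too. Thus a point outside $V(k)$ has non-constant $s$. In characteristic $0$, Lemma \ref{frob} then gives $u=s$, a contradiction. In characteristic $p\geq7$, Theorem \ref{inter} (2) and Lemma \ref{system} give $p\in S$.
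\end{proof}

It remains to embed $V$ in a smooth scheme with geometrically integral fibres, without adding rational curves. Let $V$ be defined by $f_1,\dots,f_r\in\Z[x_1,\dots,x_n]$. Introduce variables $z_0,\dots,z_r$ and put
$$
\begin{aligned}
\mathcal G&=\{z_0,\dots,z_r\}\cup\{z_0+z_i+f_i:1\leq i\leq r\},\\
\mathcal H&=\mathcal G\cup\{x_jh:h\in\mathcal G,\ 1\leq j\leq n\}.
\end{aligned}
$$
The common zeros of $\mathcal G$ form $V\times\{0\}$. Let $W$ be the affine scheme over $\Z[1/30]$ defined by
\begin{equation}\label{W}
w_{c,h}^2=1+ch,\qquad w_{c,h}\neq0\qquad(h\in\mathcal H,\ c=1,2,3,4).
\end{equation}
It is \'etale over $\A^{n+r+1}$, hence smooth.

Over any $k$ as in Notation \ref{not}, each $1+ch$ has degree one in the variables $z_i$, and its coefficients have no common factor in $k[x_1,\dots,x_n]$. So it is irreducible. Suppose that $1+ch$ and $1+c'h'$ are proportional. Comparing the terms which involve the $z_i$ gives $h=h'$, and then $c=c'$ because $h$ is not constant. The polynomials $1+ch$ are therefore multiplicatively independent modulo squares. By Kummer theory, $W_k$ is integral.

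Every point of $V(K)$ lifts to $W(K)$, with $z_i=0$ and $w_{c,h}=1$. Conversely, take a point of $W(K)$. For each $h\in\mathcal H$, the four functions $h+1/c$ are squares, so $h$ is constant by Lemma \ref{count}. In particular the $z_i$ and the $w_{c,h}$ are constant. If some $h\in\mathcal G$ is non-zero, then every $x_j=(x_jh)/h$ is constant as well. Thus a point of $W(K)\setminus W(k)$ lies over a point of $V(K)\setminus V(k)$. Together with Lemma \ref{affine}, this proves Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{main2}}

In this section $K=\F_p(t)$ with $p\geq7$, and formulas may have coefficients in $\Z[t]$. The consequences of $\Fr$ and $\Syn$ given in Lemmas \ref{frob} and \ref{syn} remain valid, because $K\subseteq\Fb_p(t)$. Moreover, for $q\geq1$ the witnesses $(x+i)^{(q+1)/2}$ of $\Fr(x,x^q)$ lie in $K$. The witnesses in Lemma \ref{complete} need not lie in $K$, so we have to replace the formula $\Bd$. We do so with a quadratic form, for which we need a non-square constant.

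Let $\NS(c)$ say that $c\neq0$, that $c^3-c$ is a square, and that there is $u$ with $\Fr(t,u)$ such that the elements
$$
(t+\theta+i)(u-\theta+i),\qquad i=0,\dots,6,
$$
are squares in the ring $K[\theta]/(\theta^2-c)$. Written in the basis $1,\theta$, this is a formula.

\begin{lemma}\label{ns}
Some $c\in K$ satisfies $\NS(c)$, and every such $c$ is a non-square element of $\F_p$.
\end{lemma}

\begin{proof}
Suppose that $\NS(c)$ holds. Then $c\in\F_p^*$, because the curve $b^2=c^3-c$ has genus one. Also $u=t^q$ for some power $q\geq1$ of $p$. If $c=e^2$ with $e\in\F_p^*$, the substitution $\theta=e$ gives $\Fr(t+e,u-e)$. So $t^q-e=t^{q'}+e$ for some power $q'\geq1$ of $p$. Setting $t=0$ gives $e=0$, a contradiction.

For the existence, we first find a non-square $c\in\F_p$ such that $c^3-c$ is a square. If $p\equiv3\pmod4$, take $c=-1$. If $p\equiv1\pmod4$, the set $\mathcal U$ of \eqref{U} has $(p-1)/2$ elements and contains neither $0$ nor $1$. So it contains a non-square $c$, and then $c(c^2-1)$ is a square. Now $\theta^p=-\theta$. With $u=t^p$, the elements above are the squares $(t+\theta+i)^{p+1}$.
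\end{proof}

Let $\Val(x)$ say that there are $c,U,y_1,y_2,y_3$ such that
$$
\NS(c),\qquad\Fr(t,U),\qquad y_1^2-cy_2^2-ty_3^2=(1+U)^2-ctx^2.
$$

\begin{lemma}\label{val}
If $\Val(x)$ holds, then $\ord_0x\geq0$. Moreover, $\Val(t^m)$ holds for every $m\geq0$.
\end{lemma}

\begin{proof}
Suppose that $\Val(x)$ holds and $\ord_0x<0$. Since $U$ is a polynomial, Hensel's lemma shows that the right-hand side equals $-cty_4^2$ for some non-zero $y_4\in\F_p((t))$. Then $y_1^2-cy_2^2=t(y_3^2-cy_4^2)$. This is impossible, because for a non-square $c\in\F_p$ the form $y^2-cz^2$ is anisotropic over $\F_p((t))$ and its non-zero values have even order.

Let $x=t^m$. Take $c$ as in Lemma \ref{ns}, and $U=t^Q$ with $Q$ a power of $p$ larger than $m$. The right-hand side is then a non-zero square in the completions of $K$ at $0$ and at $\infty$. At every other place the ternary form has unit coefficients, so it is isotropic and represents everything. We conclude by the Hasse--Minkowski theorem.
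\end{proof}

Let $\Sigma$ be the system of Lemma \ref{system}. Modify the formula $\Theta(t)$ of Section 3 as follows: keep only the shift $\sigma=t$, and replace (A) by the conditions
$$
\Val(x_j)\qquad\text{and}\qquad\Val(u_1/x_j)\qquad(j=1,\dots,n).
$$
If $p\in S$, take a $p$-solution of $\Sigma$ in $\N$ and a power $q_0>1$ of $p$ larger than all the $a_j$. The witnesses in the proof of Theorem \ref{inter} (1) lie in $K$, and the new conditions hold by Lemma \ref{val}.

Conversely, suppose that the modified formula holds in $K$. Then $u_1=t^{q_0}$ with $q_0\geq p$. By Lemma \ref{val}, the integers $a_j=\ord_0x_j$ lie between $0$ and $q_0$. By (B), they satisfy the conditions of $\Sigma$ other than the products. For a condition $a_ia_j=a_l$, Equations \eqref{mult} show as before that $q_0^L-1$ divides $a_ia_j-a_l$. Since $|a_ia_j-a_l|\leq q_0^2$ and $L\geq3$, this difference is zero. So $\Sigma$ has a $p$-solution in $\N$, and $p\in S$.\qed

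\section{Proof of Corollaries \ref{cor} and \ref{cor2}}

We start with Corollary \ref{cor}. The set $\mathcal R(V)$ is recursively enumerable, since one can list the non-constant points of $V$ over all the fields $\F_q(t)$. Conversely, let $S$ be recursively enumerable, and let $V$ be the disjoint union of the scheme $W$ of Theorem \ref{main} and of the lines $\A^1_{\F_p}$ for $p\in S\cap\{2,3,5\}$. Then $\mathcal R(V)=S$.

For the second assertion, take $S$ not recursive. Given $p$ and $d$, the existence of a non-constant point of $W$ whose coordinates have degree at most $d$ is a first order statement about $\Fb_p$, so it can be decided. A recursive bound on the least degree would therefore make $S$ recursive.

Finally, we prove Corollary \ref{cor2}. In both problems, the relation ``the system has a solution of the required kind for the prime $p$'' is recursively enumerable. So the two sets of systems are $\Sigma^0_3$ and $\Pi^0_2$ respectively. Given a recursively enumerable set $A\subseteq\N$, let $S=\{p_n:n\in A\}$, where $p_0<p_1<\cdots$ are the primes from $7$ on. The systems which Theorems \ref{main} and \ref{main2} attach to $S$ have a solution for all but finitely many $p$ exactly when $A$ is cofinite, and for infinitely many $p$ exactly when $A$ is infinite. The set of programs which list a cofinite set is $\Sigma^0_3$-complete, and the set of those which list an infinite set is $\Pi^0_2$-complete (see \cite[Chapter IV]{So}).\qed

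\end{document}
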